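\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\g{\mathfrak{g}}
\def\n{\mathfrak{n}}
\def\bk{\mathbf{k}}
\def\Gr{\mathrm{Gr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_q}

\newtheorem*{theo}{Theorem}
\newtheorem*{prop}{Proposition}

\numberwithin{equation}{section}

\begin{document}
\title{Rigged configurations and fusion products\\ for simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph{Introduction.}
Savage and Schiffmann \cite{SS} found the level $l$ fusion product of $\mathfrak{sl}_2$-modules in the homology of quiver varieties. They labelled its simple summands by crossingless matches in which certain numbers of curves are at most $l$. Their description depends on a bracketing, and they did not expect it to survive in higher rank.

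For ordinary tensor products of Kirillov--Reshetikhin modules there is a labelling, by \textit{rigged configurations} \cite{KR}, which works in every rank and needs no bracketing. The resulting fermionic formula also computes the Betti numbers of quiver varieties \cite{Lu,KN}. Since \cite{BR} it has been expected that one passes to the fusion product by discarding the configurations which contain a long string. For the trivial summand this is the level-restricted fermionic conjecture of \cite{HKOTY}. It was proved in type $A$ in \cite{ScSh2} (see also \cite{FJKLM} for $\mathfrak{sl}_2$), and as far as we know it has remained open in the other types. For a general summand, the only fermionic formula we know is the type $A$ formula of \cite{ScSh2}.

\paragraph{}We prove such a formula for every simple Lie algebra $\g$, every level and every summand. One further factor may be an arbitrary simple module. The new ingredient is a condition which reads the same in all types: \textit{every subset of the strings has non-negative cocharge}. Rigged configurations satisfying it count ordinary multiplicities (Section 3). Those with no long string count fusion multiplicities, and the cocharge records the Feigin--Loktev grading (Theorem 4.2). For $\mathfrak{sl}_2$ and three weights there is a single string, whose length is the number of curves in \cite{SS}.

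We deduce the level-restricted fermionic conjecture for perfect factors, in the alternating sum form which does not presuppose affine crystals. In the simply laced case all factors are perfect. In that case we also prove the formulas for vacuum coset characters conjectured in \cite{KKMM}, and locate the fusion product in the total cohomology of a quiver variety (Section 5). Along the way we obtain an explicit description, in all types, of Schilling's crystal of rigged configurations.

We do not obtain a rule for three arbitrary simple modules; in type $A$ that problem is treated in \cite{Fei}. Nor do we construct subvarieties as in \cite{SS}.

\medskip
\centerline{\textbf{Acknowledgments.}}
The filtration of correlation functions by diagonals is due to Feigin and Stoyanovsky \cite{FS}. Ardonne and Kedem \cite{AK} applied it to Kirillov--Reshetikhin modules, and the case $\lambda=\nu=0$ of Theorem 3.4 is contained in \cite{AK,DK}. Our growth conditions resemble the slope conditions of \cite{Ne}. The symmetry between riggings and coriggings is the $*$-involution of \cite{SaSc}. The geometric argument in 1.4 is a version of Naoi's \cite{Na}.


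\section{Fusion products for $U(\g)$.}

\paragraph{1.1.} Let $e_a,f_a,\alpha_a,\omega_a$ ($a\in I$) be the Chevalley generators, simple roots and fundamental weights of $\g$. Normalize the invariant form so that the highest root satisfies $(\theta,\theta)=2$, and put
$$d_a=2/(\alpha_a,\alpha_a),\qquad c_{ab}=d_a(\alpha_a,\alpha_b).$$
For a dominant weight $\lambda=\sum\lambda_a\omega_a$, let $V_\lambda$ be the simple module with highest weight vector $v_\lambda$, and let $V_{\lambda^*}$ be its dual.

Fix $l\ge1$, and let $P_l$ be the set of dominant weights with $(\lambda,\theta)\le l$. The affine Weyl group acts by $\sigma\cdot\mu=\sigma(\mu+\rho)-\rho$, the affine wall being $(\,\cdot\,,\theta)=l+h^\vee$. The fusion ring is a quotient of the representation ring, with basis indexed by $P_l$. The coefficient of $V_\mu$ in the class of a module $V$ is
$$[V:V_\mu]_l=\sum_\sigma \epsilon(\sigma)\,[V:V_{\sigma\cdot\mu}],$$
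where $\epsilon$ is the sign character and the sum is over the $\sigma$ with $\sigma\cdot\mu$ dominant. We write $\otimes_l$ for the product in this ring. It computes the dimensions of spaces of conformal blocks on $\mathbb{P}^1$ \cite{TUY,Te}.

\paragraph{1.2.} For $a\in I$ and $s\ge1$, the Kirillov--Reshetikhin module $K_{a,s}$ is the $\g[t]$-module generated by a vector $v$ with the relations
$$(e_bt^k)v=0,\quad (ht^k)v=\delta_{k,0}\,s\omega_a(h)v,\quad (f_bt^{k+1})v=0,\quad f_b^{\,s\delta_{a,b}+1}v=0$$
for $b\in I$, $k\ge0$ and $h$ in the Cartan subalgebra. It is graded and finite-dimensional, and in type $A$ it is just $V_{s\omega_a}$. We call it \textit{perfect of level $k$} if $s=kd_a$ with $k\in\Z$. It is then a level $k$ Demazure module \cite{FoL}.

Throughout, fix a list $\bk=((a_1,s_1),\ldots,(a_n,s_n))$, possibly empty, and set
$$K_j=K_{a_j,s_j},\qquad K=K_1\otimes\cdots\otimes K_n,\qquad |\bk|=\sum_js_j\omega_{a_j}.$$
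Write $N(z)$ for the pullback of a $\g[t]$-module $N$ under $t\mapsto t+z$, and let $t\g[t]$ act on $V_\lambda$ by zero. For distinct nonzero numbers $z_1,\ldots,z_n$ put
$$E=V_\lambda\otimes K_1(z_1)\otimes\cdots\otimes K_n(z_n).$$
Let $\n$ be the subalgebra generated by the $f_a$. By the Chinese remainder theorem $E=U(\n[t])v$, where $v$ now denotes the tensor product of the generators. The degree in $t$ filters $E$. The associated graded module $\overline E$ is the Feigin--Loktev product \cite{FeL}. Both $E$ and $\overline E$ are isomorphic to $V_\lambda\otimes K$ as $\g$-modules.

\paragraph{1.3.} For $\nu\in P_l$, let $\mathbb V_\nu$ be the level $l$ module induced from $V_\nu$ at the point $t=\infty$. Thus $t^{-1}\g[t^{-1}]$ kills $V_\nu$, and $\mathbb V_\nu=U(\g[t])\otimes_{U(\g)}V_\nu$. Its integrable quotient is
\begin{equation}\label{E:null}
L_\nu=\mathbb V_\nu\big/\,U(\g[t])\,(e_\theta t)^{l+1-(\nu,\theta)}v_\nu .
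\end{equation}
The space of conformal blocks of a finite-dimensional $\g[t]$-module $N$ is
$$\mathcal C_l(\nu,N)=\Hom_{\g[t]}(L_\nu\otimes N,\C).$$
Restriction to $v_\nu\otimes N$ identifies it with a space of highest weight vectors of weight $\nu$ in $N^*$. If $N$ is graded then so is $\mathcal C_l(\nu,N)$: we give degree $d$ to the functionals on the degree $d$ part of $N$. A subscript $q$ will indicate a graded dimension or multiplicity.

\paragraph{1.4.} The constituents of $K_j$ need not lie in $P_l$, so we must check that these spaces compute the fusion product. Put $h(\mu)=(\mu,\mu+2\rho)/2(l+h^\vee)$.

\begin{prop}
i) Let $\lambda,\nu\in P_l$. Assume that each $K_j$ is perfect of level at most $l$ or has its highest weight in $P_l$. Then
$$\dim\mathcal C_l(\nu,E)=[V_\lambda\otimes K:V_{\nu^*}]_l.$$
ii) Let $\lambda=0$, and assume that each $K_j$ is perfect of level at most $l$. Then for $N=\overline E$ and $\mu\in P_l$,
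\begin{equation}\label{E:bos}
\dim_q\mathcal C_l(\mu^*,N)=\sum_\sigma\epsilon(\sigma)\,q^{h(\sigma\cdot\mu)-h(\mu)}\,[N:V_{\sigma\cdot\mu}]_q .
\end{equation}
\end{prop}

\begin{proof}
For a finite-dimensional graded module $N$, let $\widehat N$ be the largest integrable quotient of the level $l$ module induced from $N$ at $t=0$. The multiplicity space of its simple summand of highest weight $\mu$ is dual to $\mathcal C_l(\mu^*,N)$. The dual of $\widehat N$ is $H^0(\Gr,\mathcal V_N)$, where $\mathcal V_N$ is the homogeneous bundle of level $l$ with fibre $N^*$ on the affine Grassmannian. Filter $N$ by simple modules and apply the Borel--Weil--Bott theorem \cite[Chapter VIII]{Ku}. We find that \eqref{E:bos} holds whenever $\mathcal V_N$ has no higher cohomology. We also find that this is so when all constituents of $N$ lie in $P_l$.

Nef line bundles on a convolution product of Schubert varieties have no higher cohomology. Indeed, the cohomology may be computed on a Bott--Samelson resolution. There the anticanonical class is a nef class plus the normal crossing boundary \cite[Chapter VIII]{Ku}. A positive combination of the boundary components is ample, so the Kawamata--Viehweg theorem applies.

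Now let the $K_j$ be perfect of levels $l\ge k_1\ge\cdots\ge k_n$, and put $k_{n+1}=0$. We have $K_j^*=H^0(Y_j,\mathcal O(k_j))$ for Schubert varieties $Y_j$ in the Grassmannian of the adjoint group. Let $Y=Y_1\tilde\times\cdots\tilde\times Y_n$, let $\pi_j$ be its $j$th projection to the Grassmannian, and put
$$\mathcal M=\bigotimes_j\pi_j^*\mathcal O(k_j-k_{j+1}).$$
The Beilinson--Drinfeld family over the points $(\varepsilon z_1,\ldots,\varepsilon z_n)$ deforms $(Y,\mathcal M)$ to the product of the $(Y_j,\mathcal O(k_j))$. By the vanishing above, the duals of the spaces of sections form a flat family of $\g[t]$-modules, with fibre $\bigotimes_j K_j(\varepsilon z_j)$ at $\varepsilon\ne0$. The generator $v$ is evaluation along a torus-fixed section. At $\varepsilon=0$ this section meets the dense orbit of the arc group in $Y$, so $v$ is still cyclic there. Hence $H^0(Y,\mathcal M)^*\simeq\overline E$.

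For a Schubert variety $Z\subset\Gr$, the line bundle $\pi_0^*\mathcal O(l-k_1)\otimes\mathcal M$ on $Z\tilde\times Y$ is nef. Its derived direct image on $Z$ is $\mathcal V_{\overline E}$. So $\mathcal V_{\overline E}$ has no higher cohomology on any $Z$, hence none on $\Gr$. This proves ii).

For i), extend a block to the modules induced from $V_\lambda$ and the $K_j$ at the points $0$ and $z_j$. Let $\xi$ be a long root vector. The correlation functions of the field $\xi(u)^{l+1}$ are rational in $u$. They vanish, because this field is zero on $L_\nu$. The block therefore factors through the integrable quotients $\widehat V_\lambda$ and $\widehat K_j$ \cite{FZ}. By \eqref{E:bos} at $q=1$, the class of $\widehat K_j$ in the fusion ring is that of $K_j$. Now apply \cite{TUY,Te}.
\end{proof}


\section{Rigged configurations.}

\paragraph{2.1.} A \textit{string} is a pair $x=(a,s)$, with colour $a\in I$ and length $s\ge1$. For $x=(a,s)$ and $x'=(b,s')$ set
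$$\langle x,x'\rangle=(\alpha_a,\alpha_b)\min(d_bs,d_as')=
\begin{cases}2\min(s,s')&\text{if }a=b,\\-\min(|c_{ba}|s,|c_{ab}|s')&\text{if }a\ne b.\end{cases}$$
A \textit{configuration} $X$ is a finite multiset of strings. Its weight is $\sum_{(a,s)\in X}s\alpha_a$, and $|X|$ denotes the sum of its lengths. We extend the pairing biadditively. It is positive semidefinite, being the product of the positive semidefinite kernels $(d_a\alpha_a,d_b\alpha_b)$ and $\min(s/d_a,s'/d_b)$. The vacancy numbers are
$$p_X(x)=w(x)-\langle x,X\rangle,\qquad\text{where}\quad w(a,s)=\sum_{j:\,a_j=a}\min(s,s_j).$$

A \textit{rigged configuration} is a finite multiset of strings $x$, each carrying an integer $J_x$, its rigging. The corigging is $J_x^*=p_X(x)-J_x$. For a sub-multiset $S\subset X$ we define two cocharges,
$$c(S)=\tfrac12\langle S,S\rangle+\sum_{x\in S}J_x,\qquad c^*(S)=\tfrac12\langle S,S\rangle+\sum_{x\in S}J^*_x .$$
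For dominant weights $\lambda,\nu$, let $R_\beta(\lambda,\nu)$ be the finite set of rigged configurations of weight $\beta$ such that
\begin{gather}
c(S)\ge0\quad\text{and}\quad c^*(S)\ge0\qquad\text{for all }S\subset X,\label{E:cc}\\
J_x\ge-\nu_a\quad\text{and}\quad J^*_x\ge-\lambda_a\qquad\text{for all $x\in X$ of colour }a.\label{E:rig}
\end{gather}
We write $\nu=\infty$ when the first inequality of \eqref{E:rig} is dropped, and we omit $\beta$ for the union over all weights. Exchanging riggings and coriggings gives
\begin{equation}\label{E:sym}
\#R_\beta(\lambda,\nu)=\#R_\beta(\nu,\lambda).
\end{equation}
If $\lambda=\nu=0$ then \eqref{E:cc} is automatic, and we recover the usual condition $0\le J_x\le p_X(x)$.

Fix a colour $a$ and put $g_S(k)=\langle(a,k),S\rangle$ for $k\ge0$. We shall use the following evident fact.
\begin{quote}
$(*)$ The function $w(a,\cdot)$ is concave. The function $g_S$ is convex on any interval whose interior contains no length of a string of colour $a$ in $S$.
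\end{quote}
For instance, it shows that an element of $R_\beta(0,0)$ has $p_X(a,k)\ge0$ for all $k$. Taking $k$ large, we see that $|\bk|-\beta$ is then dominant.

\paragraph{2.2.} We recall two known results. The first is the Kirillov--Reshetikhin formula, which rests on \cite{HKOTY,N,H}.

\begin{theo}[\cite{AK}, \cite{DK}]
The multiplicity of $V_{|\bk|-\beta}$ in $K$ is $\#R_\beta(0,0)$.
\end{theo}

The second concerns the following operators. The operator $\tilde e_a$ is defined when some string of colour $a$ has negative rigging. Among the strings of colour $a$ with least rigging it takes a shortest one, shortens it by one (deleting it if it becomes empty), and raises its rigging by one. The operator $\tilde f_a$ considers the strings of colour $a$ together with an empty string of rigging $0$. Among those with least rigging it takes a longest one, lengthens it by one, and lowers its rigging by one. In both cases the other riggings are adjusted so that the other coriggings do not change. Neither operator depends on $\bk$.

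Call a rigged configuration \textit{valid for $\bk$} if all its coriggings are non-negative.

\begin{theo}[\cite{Sc}, \cite{ScSc}]
Let $X\in R_\beta(0,0)$. The rigged configurations reached from $X$ by applying operators $\tilde f_a$, while remaining valid, form a crystal isomorphic to that of $V_{|\bk|-\beta}$.
\end{theo}

The simply laced case is in \cite{Sc}. The other types follow by writing $\g$ as the fixed subalgebra of a diagram automorphism of order $r$. One repeats each string of short colour over the corresponding orbit, multiplies the lengths and riggings of the other strings by $r$, and applies \cite{Kas2}.

\paragraph{2.3.} Our main combinatorial observation is that the raising operators preserve the inequalities \eqref{E:cc}.

\begin{prop}
Let $X\in R(\lambda,\infty)$, and suppose that the least rigging $J_0$ of colour $a$ is negative. Then $\tilde e_aX\in R(\lambda,\infty)$ and $\tilde f_a\tilde e_aX=X$. All riggings of colour $a$ in $\tilde e_aX$ are greater than $J_0$.
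\end{prop}

\begin{proof}
Let $x_0=(a,s)$ be the selected string and $x_0'=(a,s-1)$. Primes will refer to $\tilde e_aX$. For $x\ne x_0$ we have
$$J'_x=J_x+\langle x,x_0\rangle-\langle x,x_0'\rangle .$$
The other strings of colour $a$ and length at least $s$ thus have $J'_x\ge J_0+2$. The shorter ones have $J'_x=J_x\ge J_0+1$. If $s=1$, then $c(\{x_0\})\ge0$ forces $J_0=-1$. The last two assertions follow.

We next check that $c'\ge0$. For a subset containing $x_0$ the changes cancel, and the cocharge stays the same. If $x_0\notin S$, then
$$c'(S)=c(S)+\delta,\qquad\delta=g_S(s)-g_S(s-1),$$
and we may assume that $\delta\le-1$. Let $x_1=(a,s')$ be a longest string of colour $a$ in $S$ with $s'<s$, and let $J_1$ be its rigging. If there is none, take the empty string, with $s'=J_1=0$. In either case $J_1\ge J_0+1$. Replace $x_1$ by $x_0$ in $S$. Using $(*)$ on $[s',s]$, we get
\begin{align*}
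0\le c(S-x_1+x_0)&=c(S)+(s-s')+g_S(s)-g_S(s')+J_0-J_1\\
&\le c(S)+(s-s')(1+\delta)-1\\
&\le c(S)+\delta .
\end{align*}

Only one corigging changes, and its new value is $p_X(a,s-1)-J_0-1$. Let $S\subset X-x_0$, and put
$$\Phi(k)=c^*(S)+k+g_S(k)+p_X(a,k)=c^*(S)+k+w(a,k)-g_{X-S}(k).$$
For $x=(a,k)$ in $X-S$ we have $\Phi(k)-J_x=c^*(S+x)\ge0$. Also $\Phi(0)\ge0$. Now let $s'$ be the largest length below $s$ of a string of colour $a$ in $X-S$, or $0$ if there is none. Then $\Phi(s')\ge J_0+1$ and $\Phi(s)\ge J_0$, and $\Phi$ is concave on $[s',s]$ by $(*)$. Hence $\Phi(s-1)>J_0$. The new value of $c^*$ on $S+x'_0$ is $\Phi(s-1)-J_0-1$, which is therefore non-negative.

The same argument with $\Phi(k)=\lambda_a+p_X(a,k)$ shows that the corigging of $x_0'$ is at least $-\lambda_a$.
\end{proof}

\paragraph{2.4.} Let $T_\beta(\lambda,\nu)$ be the multiplicity of $V_{\lambda+\nu+|\bk|-\beta}$ in $V_\nu\otimes V_\lambda\otimes K$. It is zero if this weight is not dominant.

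\begin{prop}
$\#R_\beta(\lambda,\nu)\le T_\beta(\lambda,\nu)$.
\end{prop}

\begin{proof}
Let $\bk'$ be obtained by adding to $\bk$ the pairs $(a,\lambda_a)$ with $\lambda_a>0$. An element of $R(\lambda,\infty)$ has $J^*_x\ge-\min(s,\lambda_a)$ for each string $x=(a,s)$, so it is valid for $\bk'$. By Proposition 2.3, it can be raised within $R(\lambda,\infty)$ to an element of $R(\lambda,0)$, and it lies in the crystal generated by that element. If it belongs to $R(\lambda,\nu)$, then $\tilde e_a$ can be applied to it at most $\nu_a$ times. The tensor product rule for crystals \cite{Kas1} now gives
$$\#R_\beta(\lambda,\nu)\le\sum_\gamma\#R_\gamma(\lambda,0)\cdot[V_\nu\otimes V_{\lambda+|\bk|-\gamma}:V_{\lambda+\nu+|\bk|-\beta}].$$
For $\lambda=0$ the right side is $T_\beta(0,\nu)$, by the first theorem of 2.2. It follows from \eqref{E:sym} that $\#R_\gamma(\lambda,0)\le T_\gamma(\lambda,0)$ for all $\lambda$. Substituting this into the same inequality gives the result.
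\end{proof}


\section{Functional construction of the tensor product}

\paragraph{3.1.} Let $N$ be a finite-dimensional $\g[t]$-module. The induced module $\widetilde N=U(\n[t^{\pm1}])\otimes_{U(\n[t])}N$ is the direct sum of $N$ and $t^{-1}\n[t^{-1}]\widetilde N$. We extend each $\psi\in N^*$ by zero on the second summand.

For $\xi\in\n$ put $\xi(u)=\sum_k(\xi t^k)u^{-k-1}$, and let $\xi_+(u)=\xi\otimes(u-t)^{-1}$ be the part with $k\ge0$. For $v\in N$, moving $\xi_{1,+}(u_1)$ to the right gives
\begin{equation}\label{E:ward}
\begin{split}
\psi\big(\xi_1(u_1)\cdots\xi_m(u_m)v\big)={}&\sum_{i=2}^m\frac{\psi\big(\xi_2(u_2)\cdots[\xi_1,\xi_i](u_i)\cdots\xi_m(u_m)v\big)}{u_1-u_i}\\
&+\psi\big(\xi_2(u_2)\cdots\xi_m(u_m)\,\xi_{1,+}(u_1)v\big).
\end{split}
\end{equation}
So the left side is the expansion, for $|u_1|\gg\cdots\gg|u_m|\gg1$, of a rational function, called a correlation function. It has the following properties.
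\begin{enumerate}
\item It is a linear combination of products of $m$ factors. The $i$th factor is either $(u_i-u_k)^{-1}$ with $k>i$, or a matrix coefficient on $N$ of some $\xi_+(u_i)$.
\item It does not depend on the order of the fields, because $(u-u')[\xi(u),\xi'(u')]=0$. Its residue at $u_i=u_k$ is obtained by replacing two fields by their bracket.
\item Passing from $N$ to $N(z)$ translates all variables by $z$. For a tensor product, with decomposable $\psi$ and $v$, one distributes the fields among the factors in all possible ways and adds up the products of their correlation functions.
\end{enumerate}

Fix $\beta=\sum m_a\alpha_a$. Take $m=\sum m_a$ variables $u_i$ with colours $a(i)$, of which $m_a$ have colour $a$. For $N=E$ or $\overline E$, with generator $v$, put
$$F_\psi=\psi\big(f_{a(1)}(u_1)\cdots f_{a(m)}(u_m)v\big).$$
Let $N^*_{\beta,\nu}$ be the space of functionals on the weight space $N_{\lambda+|\bk|-\beta}$ such that $\psi\circ f_a^{\nu_a+1}=0$ for all $a$. Its dimension is $T_\beta(\lambda,\nu)$ by \cite{PRV}. The map $\psi\mapsto F_\psi$ is injective on it, since $N=U(\n[t])v$.

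\paragraph{3.2.} Call two colours adjacent if $c_{ab}<0$. Let $\Pi$ be the product of the $u_i-u_k$ over all pairs of variables of adjacent colours. Let $X$ be a configuration of weight $\beta$. Group the variables into blocks, with $s$ variables of colour $a$ for each string $x=(a,s)$, and set the variables of that block equal to $y_x$. Write $F_X$ for the resulting restriction of a function $F$. For $z\in\C^n$ put
$$D_X=\prod_{x=(a,s)\in X}\ \prod_{j:\,a_j=a}(y_x-z_j)^{\min(s,s_j)}.$$
For $S\subset X$, multiply the $y_x$ with $x\in S$ by a new variable $\tau$. Let $\ord_S$ be the order at $\tau=0$, and let $\deg_S$ be the degree in $\tau$. Both are additive on products. On a Laurent polynomial they are the minimum and the maximum, over its monomials, of the total degree in these variables.

Let $\mathcal F(z)$ be the space of rational functions $F$ which are symmetric in the variables of each colour and satisfy the following conditions for all $X$.
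\begin{itemize}
\item[(A)] $\Pi F$ has poles only on hyperplanes $u_i=\mathrm{const}$. It vanishes when $1-c_{ab}$ variables of colour $a$ coincide with one variable of an adjacent colour $b$.
\item[(B)] $D_X\Pi_XF_X$ is a Laurent polynomial.
\item[(C)] $\ord_S(D_XF_X)\ge-|S|$ and $\deg_SF_X\le-|S|$ for all $S\subset X$.
\item[(D)] $\ord_x(D_XF_X)\ge-\lambda_a$ for all $x=(a,s)\in X$.
\item[(E)] $\deg_xF_X\le\nu_a-2s$ for all $x=(a,s)\in X$.
\end{itemize}

\begin{prop}
If $\psi\in E^*_{\beta,\nu}$ then $F_\psi\in\mathcal F(z)$. If $\psi\in\overline E{}^*_{\beta,\nu}$ then $F_\psi\in\mathcal F(0)$.
\end{prop}

\begin{proof}
In both cases the symmetry and (A) follow from property 2. There is no pole between commuting generators, and the required vanishing says that the iterated residue belonging to $(\mathrm{ad}\,f_a)^{1-c_{ab}}f_b$ is zero.

For (E), put the fields of the string $x$ on the left. They commute with each other, so they may be replaced by
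$$f_{a,+}(y_x)^s=\big(f_ay_x^{-1}+O(y_x^{-2})\big)^s.$$
The relation $\psi\circ f_a^{\nu_a+1}=0$ persists on $\widetilde N$, because $f_a$ normalizes $t^{-1}\n[t^{-1}]$. So only terms with at most $\nu_a$ factors $f_a$ contribute, and (E) follows.

Now take $N=E$. By property 3, the pole of $F_X$ along $y_x=z_j$ can be estimated in the module $K_j$ alone. There we put the fields of $x$ on the right. The positive modes kill the generator $v_j$, so
$$f_a(y)^sv_j=\big(f_ay^{-1}+O(1)\big)^sv_j .$$
This is regular if $a\ne a_j$, and otherwise has a pole of order at most $\min(s,s_j)$. This proves (B). The same argument in $V_\lambda$ proves (D).

For (C), note that the matrix coefficients of $\xi_+(u)$ on $E$ vanish at $\infty$ and have at most a simple pole at $0$. Scale a set of variables by $\tau$ in one of the products in property 1. If $u_i$ is scaled, the $i$th factor has order at least $-1$ and degree at most $-1$. Otherwise it has order at least $0$ and degree at most $0$. This proves (C) when all strings have length one. The bounds obtained are conditions on the monomials of the Laurent polynomial in (B), so they survive restriction to any $X$. Since all $z_j$ are nonzero we have $\ord_SD_X=0$, and (C) follows.

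Finally, let $\bar\psi$ be a functional of degree $d$ on $\overline E$. Lift it to a functional $\psi$ on the same weight space of $E$, vanishing on the part of filtration degree less than $d$. The expansion of $F_\psi$ has total degree at most $-d-m$, and its component of that degree is $F_{\bar\psi}$. Hence $D_X\Pi_X(F_{\bar\psi})_X$, formed with $z=0$, is a homogeneous component of the Laurent polynomial $D_X\Pi_X(F_\psi)_X$. Conditions (C) and (D) are bounds on its monomials which do not depend on $z$. So (B), (C) and (D) hold for $F_{\bar\psi}$.
\end{proof}

\paragraph{3.3.} A configuration amounts to one partition for each colour. Write $X'\ge X$ if this inequality holds lexicographically in every colour. Order the strings of $X$ so that equal strings are consecutive, and put
$$\Delta_X=\prod_{x<x'}(y_x-y_{x'})^{\langle x,x'\rangle}.$$
To a rigging of $X$ we attach the monomial $\prod_xy_x^{J_x^*}$. Let $H_X$ be the space of Laurent polynomials which are symmetric under permutations of equal strings, and whose monomials all come from riggings satisfying \eqref{E:cc} and \eqref{E:rig}. It has a basis indexed by the elements of $R_\beta(\lambda,\nu)$ with underlying configuration $X$.

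\begin{prop}
Let $F\in\mathcal F(z)$, and suppose that $F_{X'}=0$ for all $X'>X$. Then $D_XF_X/\Delta_X\in H_X$.
\end{prop}

\begin{proof}
We first show that $F_X$ has order at least $\langle x,x'\rangle$ along $y_x=y_{x'}$. Let $x=(a,s)$ and $x'=(b,s')$. Give generic values to the variables of the other strings, and leave the variables $u'_1,\ldots,u'_{s'}$ of $x'$ free for the moment.

Suppose that $a=b$ and $s\ge s'$. Replacing $s,s'$ by $s+1,1,\ldots,1$ increases $X$. So $F$ vanishes when $u'_i$ and the $s$ variables of $x$ all equal $y_x$. Differentiate this identity in $y_x$. By symmetry, $\partial F/\partial u'_i$ vanishes there too. The restriction of $F$ is thus divisible by $\prod_i(u'_i-y_x)^2$, which gives the order $2s'$.

Suppose that $a$ and $b$ are adjacent. Expand $\Pi F$ in the differences $u_k-u'_i$, where $u_k$ runs over the $s$ variables of $x$. By (A), each monomial involves at least $s-|c_{ab}|$ of these differences. This holds for every $i$, so $\Pi_XF_X$ has order at least $s'(s-|c_{ab}|)$. Hence $F_X$ has order at least $-|c_{ab}|s'$. Exchanging $x$ and $x'$ gives the bound $-|c_{ba}|s$. For the remaining pairs of colours there is no pole.

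By (B), it follows that $D_XF_X/\Delta_X$ is a Laurent polynomial, and it has the required symmetry. Let $\prod_x y_x^{J^*_x}$ be one of its monomials, and put $J_x=p_X(x)-J^*_x$. We have
$$\ord_S\Delta_X=\tfrac12\langle S,S\rangle-|S|,\qquad\deg_S\Delta_X=\langle S,X\rangle-\tfrac12\langle S,S\rangle-|S|,$$
and $\deg_SD_X=\sum_{x\in S}w(x)$. Therefore
\begin{equation}\label{E:deg}
\begin{split}
\ord_S\Big(\Delta_X\prod_xy_x^{J^*_x}\Big)&=c^*(S)-|S|,\\
\deg_S\Big(D_X^{-1}\Delta_X\prod_xy_x^{J^*_x}\Big)&=-c(S)-|S|.
\end{split}
\end{equation}
So (C) gives \eqref{E:cc}. For $S=\{x\}$ the right sides are $J_x^*$ and $-J_x-2s$, so (D) and (E) give \eqref{E:rig}.
\end{proof}

\paragraph{3.4.} List the configurations of weight $\beta$ as $X_1,X_2,\ldots$, in any order in which larger ones come first. Let $\mathcal F^i\subset\mathcal F(z)$ be the subspace on which $F_{X_k}=0$ for all $k<i$. This filtration ends in zero, since the last configuration has only strings of length one.

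\begin{theo}
We have $\#R_\beta(\lambda,\nu)=T_\beta(\lambda,\nu)$. The map $\psi\mapsto F_\psi$ gives isomorphisms $E^*_{\beta,\nu}\simeq\mathcal F(z)$ and $\overline E{}^*_{\beta,\nu}\simeq\mathcal F(0)$. In both cases $\mathcal F^i/\mathcal F^{i+1}\simeq H_{X_i}$ for all $i$. In the second case the basis vector of $H_X$ attached to a rigging has degree $c(X)$.
\end{theo}

\begin{proof}
Proposition 3.3 embeds $\mathcal F^i/\mathcal F^{i+1}$ in $H_{X_i}$. Together with Propositions 3.2 and 2.4, this gives
$$T_\beta(\lambda,\nu)\le\dim\mathcal F\le\sum_i\dim H_{X_i}=\#R_\beta(\lambda,\nu)\le T_\beta(\lambda,\nu).$$
So all our injections are bijections. A functional of degree $d$ on $\overline E$ has a correlation function which is homogeneous of degree $-d-m$. The last assertion therefore follows from \eqref{E:deg} with $S=X$.
\end{proof}

\paragraph{Remarks.} i) Equality must hold throughout the proof of Proposition 2.4. Hence Schilling's crystal consists exactly of the valid rigged configurations with $c(S)\ge0$ for all $S$. In type $A$ a description by tableaux was given in \cite{DS}.\\
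ii) For empty $\bk$, the theorem is a Littlewood--Richardson rule for $V_\lambda\otimes V_\nu$ in all types.\\
iii) The spaces $\mathcal F(0)$, for all $\beta$ and large $\nu$, determine the annihilator of the generator of $\overline E$. So $\overline E$ does not depend on the $z_j$. This is the conjecture of \cite{FeL} for Kirillov--Reshetikhin modules together with one arbitrary simple module.


\section{Functional construction of the fusion product}

\paragraph{4.1.} From now on $\nu\in P_l$ and $\beta=\lambda+\nu+|\bk|$. For $N=E$ or $\overline E$, the space $N^*_{\beta,\nu}$ then consists of the highest weight vectors of weight $\nu$ in $N^*$. Call a string $(a,s)$ \textit{long} if $s>d_al$.

\begin{prop}
A functional $\psi\in N^*_{\beta,\nu}$ lies in $\mathcal C_l(\nu,N)$ if and only if $(F_\psi)_X=0$ for every configuration $X$ containing a long string.
\end{prop}

\begin{proof}
There is a unique $\g[t]$-invariant form $\Psi$ on $\mathbb V_\nu\otimes N$ with $\Psi(v_\nu\otimes\cdot\,)=\psi$. Since $t^{-1}\n[t^{-1}]$ kills $v_\nu$, we have
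$$F_\psi=(-1)^m\,\Psi\big(f_{a(m)}(u_m)\cdots f_{a(1)}(u_1)v_\nu\otimes v\big).$$
The field $f_a(y)^{d_al+1}$ is zero on $L_\nu$. This proves that the condition is necessary.

Conversely, assume the condition. Let $A\subset\mathbb V_\nu$ be the $\g[t]$-submodule of vectors orthogonal to $N$ under $\Psi$. Choose $a$ with $d_a=1$. The condition gives
$$\Psi\big(U(\n[t])\,f_a(y)^{l+1}\,U(\n)v_\nu\otimes v\big)=0 .$$
As $N=U(\n[t])v$, all coefficients of $f_a(y)^{l+1}V_\nu$ lie in $A$. The subspace $A$ is stable under the simply connected group of $\g$, and $f_a$ is conjugate to $e_\theta$. So the coefficients of $e_\theta(y)^{l+1}V_\nu$ also lie in $A$. With $k=(\nu,\theta)$, the leading coefficient of $e_\theta(y)^{l+1}f_\theta^kv_\nu$ is
$$\binom{l+1}{k}(e_\theta t)^{l+1-k}\,e_\theta^kf_\theta^kv_\nu .$$
This is a nonzero multiple of the vector in \eqref{E:null}. Hence $\Psi$ descends to $L_\nu\otimes N$.
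\end{proof}

\paragraph{4.2.} Let $R^l(\lambda,\nu)$ be the set of rigged configurations of weight $\lambda+\nu+|\bk|$ which satisfy \eqref{E:cc} and \eqref{E:rig} and have no long string. The following is our main result.

\begin{theo}
For every simple Lie algebra $\g$, every level $l$, all $\lambda,\nu\in P_l$ and every $\bk$,
$$\dim\mathcal C_l(\nu,E)=\#R^l(\lambda,\nu),\qquad\dim_q\mathcal C_l(\nu,\overline E)=\sum_{X\in R^l(\lambda,\nu)}q^{c(X)} .$$
Assume that each $K_j$ is perfect of level at most $l$ or has its highest weight in $P_l$. Then the multiplicity of $V_{\nu^*}$ in $V_\lambda\otimes_lK_1\otimes_l\cdots\otimes_lK_n$ is $\#R^l(\lambda,\nu)$.
\end{theo}

\begin{proof}
If $X$ has a long string, then so does every $X'\ge X$. We may therefore choose the list in 3.4 so that the configurations with a long string are $X_1,\ldots,X_{i-1}$. By Proposition 4.1 the space of conformal blocks is $\mathcal F^i$. Theorem 3.4 gives its dimension and its graded dimension. The last assertion follows from Proposition 1.4.
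\end{proof}

\paragraph{Remarks.} i) For simply laced $\g$, the assumption just says that $s_j\le l$. No ordering or bracketing of the factors enters the rule.\\
ii) Let $\g=\mathfrak{sl}_2$ and $n=1$, and identify weights with integers. When the triangle inequalities hold, the only configuration that occurs is one string of length $(\lambda+\nu+s_1)/2$. We recover the bound on the number of curves in \cite[4.2]{SS}.\\
iii) The inequalities \eqref{E:cc} cannot be omitted. Take $\g=\mathfrak{sl}_3$, $\lambda=\nu=\theta$ and $K=V_{\omega_1}\otimes V_{\omega_2}$. The configuration with lengths $2,1$ in each colour has four riggings satisfying \eqref{E:rig}, and two of them satisfy \eqref{E:cc}. The configuration with one string of length $3$ in each colour has one. Accordingly, the multiplicity is $2$ at level $2$, and $3$ at higher levels.


\section{Fermionic formulas and quiver varieties}

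\paragraph{5.1.} Let $m_{a,s}$ be the number of strings $(a,s)$ in $X$. The fermionic forms of \cite{HKOTY} are, up to normalization,
$$M_\eta(q)=\sum_Xq^{\frac12\langle X,X\rangle}\prod_{a,s}\qbin{p_X(a,s)+m_{a,s}}{m_{a,s}},$$
summed over the configurations of weight $|\bk|-\eta$ with non-negative vacancy numbers. The level-restricted form $M^l(q)$ is the part of $M_0(q)$ coming from configurations with no long string.

\begin{theo}
Let the $K_j$ be perfect of level at most $l$. For all $\mu\in P_l$,
$$\sum_\sigma\epsilon(\sigma)\,q^{h(\sigma\cdot\mu)-h(\mu)}M_{\sigma\cdot\mu}(q)=\sum_{X\in R^l(0,\mu^*)}q^{c(X)} .$$
For $\mu=0$ the right side is $M^l(q)$.
\end{theo}

\begin{proof}
When $\lambda=\nu=0$, summing over riggings produces the $q$-binomial coefficients. This gives the last assertion. With Theorem 3.4 it also gives $[\overline E:V_\eta]_q=M_\eta(q)$. Now compare \eqref{E:bos} with Theorem 4.2.
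\end{proof}

The conjecture of \cite{HKOTY} equates $M^l(q)$ with a sum over level-restricted paths in a tensor product of affine crystals. That sum is an alternating sum of classically restricted path sums \cite{ScSh1}. It is therefore our left side wherever the classically restricted sums are known to equal the $M_\eta(q)$, for instance in all nonexceptional types \cite{OSS}.

\paragraph{5.2.} From now on $\g$ is simply laced. Write $l=l_1+\cdots+l_r$ with $l_i\ge1$, and let $B=\{l_1,l_1+l_2,\ldots,l\}$. Consider the module
$$L=L(l_1\Lambda_0)\otimes\cdots\otimes L(l_r\Lambda_0)$$
over the affine Lie algebra. The vacuum character of the corresponding coset is
$$b(q)=\sum_{d\ge0}\,[L:L(l\Lambda_0-d\delta)]\,q^d .$$
Let $p_1,\ldots,p_{l-1}$ run over the dominant weights in the root lattice, and put $p_0=p_l=0$. Write
$$p_i=\sum_ap_{i,a}\omega_a,\qquad p_{i-1}-2p_i+p_{i+1}=\sum_an_{i,a}\alpha_a,\qquad e(p)=\frac12\sum_{i=1}^l|p_i-p_{i-1}|^2 .$$
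As usual $(q)_k=(1-q)\cdots(1-q^k)$. The $q$-binomial coefficient below is zero if $n_{i,a}<0$.

\begin{theo}
$$b(q)=\sum_{p}q^{e(p)}\prod_{a\in I}\Bigg(\prod_{i\in B}\frac1{(q)_{p_{i,a}}}\prod_{\substack{0<i<l\\ i\notin B}}\qbin{p_{i,a}+n_{i,a}}{p_{i,a}}\Bigg).$$
\end{theo}

\begin{proof}
Choose dominant weights $\mu_i$ in the root lattice for $i\in B$, and put $\mu_i=0$ otherwise. Let $\gamma_i=\sum_{k\ge i}\mu_k$ and $e_0=\frac12\sum_{i=1}^l|\gamma_i|^2$. Take $\lambda=0$, and let $\bk$ contain $(\mu_i)_a$ copies of $(a,i)$.

For $X\in R^l(0,0)$ put $p_{i,a}=p_X(a,i)$, and let $\beta_i$ be the sum of the $\alpha_a$ over the strings $(a,s)$ with $s\ge i$. Then $\beta_i=\gamma_i+p_{i-1}-p_i$. Hence
$$\sum_am_{a,i}\alpha_a=\mu_i+p_{i-1}-2p_i+p_{i+1}\quad(i<l),\qquad\sum_am_{a,l}\alpha_a=\mu_l+p_{l-1}.$$
Conversely, every $p$ for which these $m_{a,i}$ are non-negative arises from a unique configuration. From $\langle X,X\rangle=\sum_i|\beta_i|^2$ we obtain
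\begin{align*}
\tfrac12\langle X,X\rangle&=e_0-\sum_i(\mu_i,p_i)+e(p),\\
\sum_{x\in X}p_X(x)&=\sum_i(\mu_i,p_i)-2e(p).
\end{align*}
So $e_0-c(X)=e(p)+\sum_xJ_x^*$. Now let all coordinates of the $\mu_i$, for $i\in B$, tend to infinity. The form $e(p)$ is positive definite, so $q^{e_0}M^l(q^{-1})$ converges coefficientwise to the right side of the theorem.

On the other hand, $\overline E=H^0(Y,\mathcal M)^*$ as in 1.4. This is the $\g[t]$-submodule of $L$ generated by the tensor product of the extremal vectors attached to the translations $\gamma_i$, $i\in B$ \cite{LLM,Na}. Its generator has energy $e_0$, and these submodules exhaust $L$. Let $L[d]$ be the subspace of energy $d$. By Theorem 5.1, the coefficient of $q^d$ in $q^{e_0}M^l(q^{-1})$ converges to the finite sum
$$\sum_\sigma\epsilon(\sigma)\,\big[L[d+h(\sigma\cdot0)]:V_{\sigma\cdot0}\big].$$
By the Weyl--Kac formula this is $[L:L(l\Lambda_0-d\delta)]$.
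\end{proof}

For $r=2$ these are the vacuum character formulas proposed in \cite{KKMM}. The case $\g=E_8$, $l_1=l_2=1$ is the identity for the Ising model proved in \cite{WP}. For $r=l$ no $q$-binomial coefficients remain. We then get the Nahm sum of the matrix $C(A_{l-1})\otimes C(\g)^{-1}$, restricted to the root lattice, where $C$ denotes the Cartan matrix.

\paragraph{5.3.} We finally return to quiver varieties. Take $\lambda=0$ and all $s_j=1$. Then $\overline E$ is the local Weyl module of highest weight $|\bk|$ \cite{FoL}. By \cite{KN}, this is the total homology of Nakajima's Lagrangian quiver variety $\mathcal L(|\bk|)$. On each connected component, the part of degree $d$ is $H_{top-2d}$. Every cohomology class thus has a correlation function.

Consider the highest weight vectors in $H^*(\mathcal L(|\bk|))$, with weights in $P_l$, whose correlation functions vanish whenever $l+1$ variables of the same colour coincide. Let $H^*_l$ be the $\g$-submodule that they generate.

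\begin{theo}
The dual of $H^*_l$ is isomorphic to $K_1\otimes_l\cdots\otimes_lK_n$ as a $\g$-module. The multiplicity of $V_\nu$ in the part of $H_l^*$ of cohomological degree $top-2d$ is the number of $X\in R^l(0,\nu)$ with $c(X)=d$.
\end{theo}

\begin{proof}
By Proposition 4.1, $H^*_l=\bigoplus_{\nu\in P_l}\mathcal C_l(\nu,\overline E)\otimes V_\nu$. Each $K_j$ is perfect of level one, so Theorem 4.2 applies.
\end{proof}


\end{document}
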